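\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\dd}{{\rm d}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Xt}{\widetilde{X}}
\newcommand{\Ft}{\widetilde{F}}
\newcommand{\msn}{\par\medskip\noindent}
\newcommand{\ms}{\par\medskip}
\newcommand{\sect}[1]{\par\bigskip\bigskip\centerline{\bf #1}\par\bigskip\noindent}
\begin{document}
\title[Frobenius liftings of Fano varieties]{Frobenius liftings of Fano varieties with Picard number one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
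We prove that projective space is the only smooth Fano variety of Picard number one in characteristic $p>0$ which lifts modulo $p^2$ together with its Frobenius morphism. This settles the Picard number one case of a conjecture of Achinger, Witaszek and Zdanowicz, in every dimension and characteristic. The main point is that the divided differential of the lifting preserves logarithmic forms along any divisor covered by non-free rational curves. We also show that a reduced divisor on projective space which is compatible with a lifting of Frobenius is a union of linearly independent hyperplanes.
\end{abstract}
\maketitle

\sect{Introduction}
Let $X$ be a smooth connected projective variety of dimension $n\ge1$ over an algebraically closed field $k$ of characteristic $p>0$. A {\it Frobenius lifting} of $X$ consists of a flat lifting $\Xt$ over the ring $W_2(k)$ of Witt vectors of length two and a morphism $\Ft:\Xt\to\Xt$ lifting the absolute Frobenius morphism $F$. If one exists, $X$ is called {\it $F$-liftable}. Toric varieties and ordinary abelian varieties are $F$-liftable.

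Achinger, Witaszek and Zdanowicz \cite[Conjecture~1]{AWZ1} conjectured that every $F$-liftable $X$ has a finite \'etale Galois covering which is a toric fibration over an ordinary abelian variety. For $K_X$ numerically trivial, this follows from the work of Mehta and Srinivas \cite{MS}. For a Fano variety of Picard number one, the conjecture says that $X\cong\PP^n$. Many flag varieties were excluded in \cite{PS}, \cite{BTLM}. The conjecture was proved in \cite{AWZ1} for homogeneous spaces, and for Fano varieties of Picard number one with {\it nef tangent bundle}. For surfaces and Fano threefolds, and for the approach through Bott vanishing, see \cite{AWZ2}, \cite{To}, \cite{KT}. We remove the assumptions on the tangent bundle and on the dimension.
\msn
{\bf Theorem~1.} {\it An $F$-liftable smooth Fano variety of Picard number one is isomorphic to $\PP^n$.}
\msn
{\bf Corollary~1.} {\it If $X$ is $F$-liftable and has Picard number one, then either $X\cong\PP^n$, or $X$ has a finite \'etale Galois covering by an ordinary abelian variety.}
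\ms
By a {\it rational curve} we mean a non-constant morphism $\ph:\PP^1\to X$, and its {\it degree} is $\deg\ph^*T_X$. It is {\it free} if $\ph^*T_X$ is globally generated, and {\it very free} if $\ph^*T_X$ is ample. Theorem~1 comes from a statement which is valid for any Picard number.
\msn
{\bf Theorem~2.} {\it Let $X$ be an $F$-liftable smooth Fano variety which is not isomorphic to $\PP^n$. Then there are a nonzero effective divisor $Z$ on $X$ and a free rational curve $\ph$, of minimal degree among the free ones, such that $\deg\ph^*\OO_X(Z)=0$.}
\ms
To describe the proof, write $\Om:=\Om^1_X$. A Frobenius lifting gives a $p$-linear map
$$\xi:=p^{-1}\Ft^*:\Om\to\Om.\leqno(1)$$
Its determinant vanishes on an effective divisor $\Delta\sim(1-p)K_X$. Put $U:=X\setminus\Delta$. The solutions of $\xi(\om)=\om$ form a finite \'etale covering $V_U\to U$ of degree $p^n$, see (1.3) below.

If a free curve $\ph$ meets $U$, the maximal trivial subbundle of $\ph^*\Om$ is spanned by such solutions. So only finitely many subspaces of a given cotangent space arise in this way. This observation, and its combination with Mori's characterization of $\PP^n$, are due to \cite{AWZ1}. The subspaces define a finite covering of $X$, which may a priori be ramified where the curves cease to be free. (A similar difficulty occurs for endomorphisms of complex Fano manifolds, see \cite{HM}, \cite{HN}.) The following result excludes this ramification.
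\msn
{\bf Proposition~1.} {\it Fix a Frobenius lifting of $X$.

{\rm(i)} Every non-free rational curve is contained in $\Delta$.

{\rm(ii)} Let $D$ be a prime divisor in which the points lying on non-free rational curves are dense. Then, at the generic point of $D$, the map $\xi$ induces an isomorphism
$$F^*\Om(\log D)\buildrel\sim\over\longrightarrow\Om(\log D).\leqno(2)$$
In particular, the covering $V_U\to U$ is unramified along $D$.}
\ms
This is an analogue of Nakayama's observation \cite{Na} that a negative curve on a surface is totally invariant under an iterate of any surjective endomorphism; compare also \cite{AWZ2}. We prove it by restricting the $(p-1)$-jet of $\xi$ to one curve at a time. So no separability assumption on the family of curves covering $D$ is needed.

A reduced divisor $D\subset X$ is {\it compatible} with $\Ft$ if it lifts to a relative Cartier divisor $\widetilde D\subset\Xt$ with $\Ft^*\widetilde D=p\widetilde D$. The same circle of ideas gives the logarithmic version of Theorem~1, with no hypothesis on the singularities of $D$.
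\msn
{\bf Theorem~3.} {\it Let $X$ be a smooth Fano variety of Picard number one, and $D$ a reduced divisor compatible with a Frobenius lifting of $X$. Then $X\cong\PP^n$, and $D$ is a union of coordinate hyperplanes for a suitable system of homogeneous coordinates.}
\msn
{\bf Remark~1.} We do not prove the conjecture of \cite{AWZ1} for Picard number at least two. For such Fano varieties, Theorem~2 is only a necessary condition for $F$-liftability.
\ms
Section~1 collects the facts about Frobenius liftings and rational curves that we use. Section~2 contains the proofs of Proposition~1, Theorems~1 and 2, and Corollary~1. Theorem~3 is proved in Section~3, and Section~4 gives two examples.

\sect{1. Frobenius liftings and rational curves}
In this section we set up the notation and recall known results, with short proofs where convenient.
\msn
{\bf 1.1.~The map $\xi$} (see \cite{MS}, \cite{BTLM}, \cite{AWZ1}). Let $\tilde a$ be a local lifting of $a\in\OO_X$, and write $\Ft^*\tilde a=\tilde a^p+pa'$ with $a'\in\OO_X$. The map (1) is additive, and is given by
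$$\xi(b\,\dd a)=b^p\,(a^{p-1}\dd a+\dd a').\leqno(1.1.1)$$
So $\xi(\om)$ is closed for every $\om$, and
$$C(\xi(\om))=\om,\leqno(1.1.2)$$
where $C$ is the Cartier operator. Take local coordinates $x_1,\dots,x_n$, put $\dd x:=\dd x_1\wedge\dots\wedge\dd x_n$, and define $\delta$ by
$$\xi(\dd x_1)\wedge\dots\wedge\xi(\dd x_n)=\delta\,\dd x.$$
Since $C$ is multiplicative, we have $C(\delta\,\dd x)=\dd x$. In particular $\delta\ne0$, and it is a local equation of $\Delta$. If $\delta=s^pg$, then $\dd x=s\,C(g\,\dd x)$, so that $s$ is a unit. Hence
$${\rm mult}_D\,\Delta\le p-1\quad\hbox{for every prime divisor }D.\leqno(1.1.3)$$

Moreover $\bigwedge^n\xi$ makes $\om_X$ a direct summand of $F_*\om_X$. For an ample line bundle $A$, it follows that $H^i(\om_X\otimes A)$ injects into $H^i(\om_X\otimes A^{p^m})$ for every $m$. By Serre vanishing we get
$$H^i(X,\om_X\otimes A)=0\quad(i>0).\leqno(1.1.4)$$
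\msn
{\bf 1.2.~Lemma.} {\it Assume $X$ is Fano and $F$-liftable. Then $X$ is simply connected, and there is no nonzero $\om\in H^0(X,\Om)$ with $\xi(\om)=\om$.}
\msn
{\it Proof.} By (1.1.4) we have $\chi(\OO_X)=1$. A connected finite \'etale covering $X'\to X$ is again Fano, and $\xi$ pulls back to it with (1.1.2) preserved. So $\chi(\OO_{X'})=1$ too, and the covering has degree one.

If $L$ is a torsion line bundle, then $h^0(L)=\chi(L)=\chi(\OO_X)=1$ by (1.1.4), so $L$ is trivial. A global form fixed by $\xi$ is closed and fixed by $C$, by (1.1.2). The group of closed global $1$-forms fixed by $C$ is isomorphic to the $p$-torsion subgroup of ${\rm Pic}\,X$, see \cite[III, 4.14]{Mi}. Hence it vanishes.\qed
\msn
{\bf 1.3.~Fixed vectors.} Let $\E$ be a vector bundle of rank $r$ on an $\FF_p$-scheme $S$, with a $p$-linear endomorphism $\xi$. Such a pair can be pulled back by any morphism $S'\to S$. We call $\xi$ {\it invertible} if the associated linear map $F^*\E\to\E$ is an isomorphism.

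Let $\E^\xi$ be the closed subscheme of the total space of $\E$ defined by $\xi(v)=v$. In a local basis its equations are
$$v_i=\textstyle\sum_jb_{ij}v_j^p\quad(1\le i\le r).$$
By the Jacobian criterion, $\E^\xi$ is \'etale over $S$. If $\xi$ is invertible, the equations can be solved for the $v_j^p$, so that $\E^\xi\to S$ is finite \'etale of degree $p^r$. If in addition $S$ is the spectrum of a separably closed field, the fixed vectors span $\E$. Indeed, fixed vectors which are independent over $\FF_p$ are linearly independent, as one sees by applying $\xi$ to a shortest relation.

In the situation of (1.1), set $V:=\Om^\xi$. This is \'etale over $X$, and its restriction $V_U$ is finite over $U$. Let $K:=k(X)$, and let $K_V/K$ be the finite Galois extension generated by the coordinates of the $p^n$ fixed vectors of the generic fiber of $\Om$.
\msn
{\bf 1.4.~Free curves.} The following facts hold in any characteristic, see \cite{Mo} and \cite[II.3 and V.1]{Ko}.
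\ms
(a) If $X$ is Fano, every point lies on a rational curve of degree at most $n+1$.

(b) The free curves form a smooth open subscheme of $\Hom(\PP^1,X)$. For each connected component $H$ of it, the evaluation morphism $\ev:H\times\PP^1\to X$ is smooth.
\ms
A rational curve $\ph$ is very free if and only if $H^0(\ph^*\Om)=0$. In that case the normalization of its image is also very free, and has nonzero differential $\OO(2)\to\bigoplus_i\OO(a_i)$ with all $a_i\ge1$. So $\ph$ has degree at least $n+1$. If equality holds, then $\ph$ is birational onto its image, $\dd\ph$ vanishes nowhere, and
$$\ph^*T_X\cong\OO(2)\oplus\OO(1)^{n-1}.\leqno(1.4.1)$$

The next statement is what Mori's proof of Hartshorne's conjecture gives, see \cite{Mo}, \cite[V.3]{Ko}. We recall the argument, to make clear that only curves of degree at most $n+1$ enter.
\msn
{\bf 1.5.~Proposition} (Mori). {\it Let $X$ be Fano and simply connected. Assume there is a point $x\in X$ such that every rational curve of degree at most $n+1$ through $x$ is very free. Then $X\cong\PP^n$.}
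\msn
{\it Proof.} We may assume $n\ge2$. By (1.4), the minimal degree of a rational curve through $x$ is $n+1$. Let $M$ be a connected component of the scheme of curves $\ph$ of this degree with $\ph(0)=x$. By (1.4.1) it is smooth of dimension $n+1$. It is a principal ${\rm Aut}(\PP^1,0)$-bundle over a smooth variety $B$ of dimension $n-1$, and $B$ is proper because the degree is minimal, see \cite[II.2.14--16]{Ko}. Dividing $M\times\PP^1$ by the same group, we get a $\PP^1$-bundle $R\to B$ with a section $\sigma$, and a morphism $R\to X$ contracting $\sigma$ to $x$.

The tangent space of $M$ at $\ph$ is $H^0(\ph^*T_X(-1))$, and $\ph^*T_X(-1)$ is globally generated. So the maps $\ph\mapsto\ph(t)$ for $t\ne0$ and $\ph\mapsto\ph'(0)\in T_xX$ are smooth. It follows that $R\setminus\sigma\to X$ and the tangent map $B\to\PP(T_xX)$ are \'etale. Thus $B\cong\PP^{n-1}$, and the normal bundle of $\sigma$ is the tautological bundle $\OO(-1)$. Since $H^1(\PP^{n-1},\OO(1))=0$, the bundle $R$ is the blow-up of $\PP^n$ at a point, with exceptional divisor $\sigma$. We obtain a morphism $\PP^n\to X$ which is \'etale outside one point. It is finite, hence \'etale by the purity of the branch locus \cite[X.3]{SGA1}. So it is an isomorphism.\qed

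\sect{2. Proofs of the main results}
In this section we first establish Proposition~1. We then use it to show that the covering defined by a family of minimal free curves is trivial.
\msn
{\bf 2.1.~Proof of Proposition~1.} Let $\J$ be the bundle of $(p-1)$-jets of sections of $\Om$. Its fiber at a closed point $x$ is $\Om_x/\mm_x^p\,\Om_x$. It has a filtration by subbundles with graded pieces
$$\Sym^j\Om\otimes\Om\quad(0\le j\le p-1),\leqno(2.1.1)$$
where the piece with $j=p-1$ is a subbundle. (This is the first part of the canonical filtration of $F^*F_*\Om$, compare \cite{Su}.) Since $a^p\otimes1-1\otimes a^p$ belongs to the $p$-th power of the ideal of the diagonal, taking $(p-1)$-jets commutes with multiplication by $p$-th powers. So the map sending $\om$ to the jet of $\xi(\om)$ is $p$-linear, and defines a morphism of vector bundles
$$J:F^*\Om\to\J.$$

Let $\ph$ be a non-free rational curve. Write $\ph^*\Om=P\oplus P'$, where $P\cong\OO(a)^r$ with $r\ge1$, and all line bundle summands of $P'$ have degree less than $a$. We have $a>0$ by assumption. The pull-back of (2.1.1) is a sum of line bundles of degree at most $(j+1)a\le pa$, and the degree $pa$ occurs only in $\Sym^{p-1}P\otimes P$. So the quotient of $\ph^*\J$ by this subbundle is a successive extension of line bundles of degree less than $pa$. Since $F^*P\cong\OO(pa)^r$, we get
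$$(\ph^*J)(F^*P)\subset\Sym^{p-1}P\otimes P.\leqno(2.1.2)$$

Take a closed point $t\in\PP^1$, put $x:=\ph(t)$, and view the fiber $P_t$ as a subspace of $\mm_x/\mm_x^2$. For any local $1$-form $\tau$ with $\tau(x)\in P_t$, the inclusion (2.1.2) says that
$$\xi(\tau)\in\mm_x^{p-1}\Om_x,\quad\hbox{and its class modulo $\mm_x^p\,\Om_x$ lies in }\Sym^{p-1}P_t\otimes P_t.\leqno(2.1.3)$$
Choose local coordinates $x_1,\dots,x_n$ centered at $x$ such that $\dd x_1,\dots,\dd x_r$ span $P_t$. The first $r$ columns of the matrix of $\xi$ then have entries in $\mm_x^{p-1}$, so that
$$\delta\in\mm_x^{r(p-1)}.\leqno(2.1.4)$$
In particular $x\in\Delta$. This proves (i).

Now let $D$ be as in (ii). By (i) it is a component of $\Delta$. Let $m$ be its multiplicity, and $s$ a local equation of $D$. Assume that the above point $x$ belongs to $D$ and is a smooth point of the support of $\Delta$. Then $\delta$ is a unit times $s^m$ near $x$. Comparing (1.1.3) and (2.1.4), we get
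$$r=1,\qquad m=p-1.\leqno(2.1.5)$$
By (2.1.3), $\xi(\dd x_1)$ is a constant multiple of $x_1^{p-1}\dd x_1$ modulo $\mm_x^p\,\Om_x$. Hence $\delta$ is a constant multiple of $x_1^{p-1}$ modulo $\mm_x^p$. It is also a nonzero constant multiple of $s^{p-1}$ modulo $\mm_x^p$. So $s$ and $x_1$ have proportional linear parts, that is, $P_t$ is spanned by $\dd s$. Applying (2.1.3) to $\tau=\dd s$, we obtain
$$\xi(\dd s)\in k\,s^{p-1}\dd s+\mm_x^p\,\Om_x.\leqno(2.1.6)$$

By hypothesis, (2.1.6) holds at a dense set of points $x\in D$. Take coordinates $s,y_2,\dots,y_n$ on an open set meeting $D$, and write
$$\xi(\dd s)=b_1\dd s+\textstyle\sum_{i\ge2}b_i\,\dd y_i.$$
The order of a function along $D$ equals its multiplicity at a general point of $D$. So $b_1$ is divisible by $s^{p-1}$, and the other $b_i$ are divisible by $s^p$. Therefore $\xi(\dd s/s)=s^{-p}\xi(\dd s)$ is a logarithmic form, and $\xi$ preserves $\Om(\log D)$ at the generic point of $D$. Its determinant in the basis $\dd s/s,\dd y_2,\dots,\dd y_n$ has order $m+1-p$ along $D$, which is zero by (2.1.5). This gives (2).

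By (1.3), the generic fiber of $V$ now extends to the finite \'etale scheme $\Om(\log D)^\xi$ over $\OO_{X,D}$. So $K_V/K$ is unramified along $D$, and the proof is complete.\qed
\msn
{\bf 2.2.~The covering defined by minimal curves.} From here to the end of (2.5), $X$ is Fano and a Frobenius lifting is fixed. Free curves exist by (1.4)(a) and Proposition~1(i). Let $e$ be their minimal degree, and $H$ a connected component of the scheme of free curves of degree $e$. It is a smooth variety, stable under reparametrization by the connected group ${\rm PGL}_2$. Set
$$b:=\min\,\{h^0(\ph^*\Om)\mid\ph\in H\},$$
and let $H^\circ\subset H$ be the open subset where the minimum is attained. For $\ph\in H^\circ$, the bundle $\ph^*\Om$ is the sum of $\OO^b$ and of line bundles of negative degree. By base change, the trivial parts form a subbundle
$$\T\subset\ev^*\Om\,|_{H^\circ\times\PP^1}\leqno(2.2.1)$$
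of rank $b$. It is generated by the sections of $\ev^*\Om$ over open sets of the form $H'\times\PP^1$. So it is stable under the pull-back of $\xi$.

Put $L:=k(H\times\PP^1)\supset K$. The generic fiber $\T_L$ is an $L$-point of the Grassmannian of $b$-dimensional subspaces of $\Om_K$. The map $\xi$ is invertible on $\Om_K\otimes L$, hence also on the stable subspace $\T_L$. By (1.3), this subspace is spanned by fixed vectors over a separable closure of $L$, and all fixed vectors are defined over $K_V$. So the image of our $L$-point is a closed point of the Grassmannian, and its residue field $K'$ has $K$-embeddings
$$K'\subset L,\qquad K'\subset K_V.\leqno(2.2.2)$$

Let $\pi:Y\to X$ be the normalization of $X$ in $K'$. It is finite and generically \'etale. Since $H\times\PP^1$ is normal, there is a dominant morphism
$$g:H\times\PP^1\to Y\quad\hbox{with}\quad\pi\circ g=\ev.$$
It satisfies
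$$g(\ph\circ\gamma,\gamma^{-1}(t))=g(\ph,t)\quad(\gamma\in{\rm PGL}_2),\leqno(2.2.3)$$
because the left-hand side maps the connected group ${\rm PGL}_2$ into a finite fiber of $\pi$.
\msn
{\bf 2.3.~Lemma.} {\it If a closed point $y\in Y$ is not in the image of $g$, then $\pi(y)$ lies on a non-free rational curve.}
\msn
{\it Proof.} Since $g$ is dominant, there are a smooth pointed curve $(B,0)$ and a morphism $B\setminus\{0\}\to H\times\PP^1$ whose composition with $g$ extends to $B$ and sends $0$ to $y$. (Take a curve in the closure of the graph of $g$, for a projective compactification of $H\times\PP^1$.) Its first component gives a morphism $(B\setminus\{0\})\times\PP^1\to Y$. Blowing up points of $B\times\PP^1$ over $0$, we extend this to a morphism $h:S\to Y$ from a smooth surface.

The fiber $S_0=\sum_im_iC_i$ is connected, its components are smooth rational curves, and $y\in h(S_0)$. The numbers $e_i:=-(\pi h)^*K_X\cdot C_i$ are nonnegative, and satisfy
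$$\textstyle\sum_im_ie_i=e.\leqno(2.3.1)$$
Here $e_i=0$ if and only if $h$ contracts $C_i$. As $h(S_0)$ is connected and is not a point, $y$ lies in the image of a non-contracted component, say $C_1$. We claim that $\pi h|_{C_1}$ is not free.

Suppose it is free. Then $e_1\ge e$. By (2.3.1) we get $m_1=1$, and $h$ contracts all the other components. If $S_0$ is reducible, then all $C_i^2$ are negative, and
$$2=-K_S\cdot S_0=\textstyle\sum_im_i\,(2+C_i^2).$$
So there is a $(-1)$-curve different from $C_1$ in $S_0$, and $h$ factors through its contraction. Repeating this and shrinking $B$, we may assume $S=B\times\PP^1$.

Now $\pi h$ is a family of free curves, and its members over $B\setminus\{0\}$ belong to $H$. So it defines a morphism $B\to H$. By (2.2.3), the composition $B\times\PP^1\to H\times\PP^1\to Y$ coincides with $h$ over $B\setminus\{0\}$, hence everywhere. Thus $y$ is in the image of $g$, contrary to the assumption.\qed
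\msn
{\bf 2.4.~Proposition.} {\it The morphism $\pi:Y\to X$ is an isomorphism.}
\msn
{\it Proof.} By the purity of the branch locus and Lemma~(1.2), it suffices to show that $\pi$ is \'etale at the generic point of every prime divisor $E\subset Y$. Set $D:=\pi(E)$.

Assume first that the image of $g$ contains a dense subset of $E$. Since $\ev$ is smooth, $\ev^{-1}(D)$ is a reduced divisor whose components dominate $D$. One of them, say $E'$, dominates $E$. We get extensions of discrete valuation rings
$$\OO_{X,D}\subset\OO_{Y,E}\subset\OO_{H\times\PP^1,E'}.$$
By the smoothness of $\ev$, the total extension has ramification index one, and its residue field extension is separable. The first extension inherits both properties. So $\pi$ is \'etale at the generic point of $E$.

In the remaining case, a dense open subset of $E$ is disjoint from the image of $g$. By Lemma~(2.3), the divisor $D$ satisfies the hypothesis of Proposition~1(ii). Hence $K_V/K$ is unramified along $D$, and so is $K'/K$ by (2.2.2).\qed
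\msn
{\bf 2.5.~Proof of Theorem~2.} We first show that $H$ can be chosen with $b>0$. If $e\le n$, no curve of degree $e$ is very free, and any $H$ will do. Assume $e\ge n+1$, and take $x\in U$. As $X\not\cong\PP^n$, Proposition~(1.5) gives a rational curve $\ph$ through $x$ which has degree at most $n+1$ and is not very free. It is free by Proposition~1(i), so its degree is $e$. Let $H$ be the component containing it.

Since $\ph$ meets $U$, the map $\xi$ is injective on $H^0(\ph^*\Om)\ne0$. By (1.3) it has a nonzero fixed vector. This means that $\ph$ lifts to $V^*$, the complement of the zero section in $V$. (The zero section is open and closed in $V$.) The morphism $V^*\to X$ is \'etale, and hence so is $\Hom(\PP^1,V^*)\to\Hom(\PP^1,X)$. Therefore all curves in a neighborhood of $\ph$ lift to $V^*$, and are not very free. So $b>0$.

By Proposition~(2.4) we have $K'=K$, that is, $\T_L$ is obtained by extension of scalars from a subspace of $\Om_K$. Let $\W\subset\Om$ be the saturated subsheaf with this generic fiber. It has rank $b$ and is stable under $\xi$. It is a subbundle of $\Om$ on an open set $X^\circ$ whose complement has codimension at least two. Since $\ev$ is flat, the inverse image of this complement does not dominate $H$. So a general $\ph\in H$ has its image in $X^\circ$. The subbundles $\ev^*\W$ and $\T$ agree generically, hence wherever both are defined. Thus
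$$\ph^*\W\cong\OO^b\quad\hbox{for general }\ph\in H.\leqno(2.5.1)$$

The determinant of $F^*\W\to\W$ on $X^\circ$ extends to a nonzero section of the line bundle $(\det\W)^{1-p}$ on $X$. Let $Z$ be its divisor. By (2.5.1) we have $\deg\ph^*\OO_X(Z)=0$.

It remains to see that $Z\ne0$. Otherwise $\xi$ is invertible on $\W|_{X^\circ}$, and its fixed vectors form a finite \'etale covering of $X^\circ$ of degree $p^b>1$. By purity and Lemma~(1.2), $X^\circ$ is simply connected, so this covering is trivial. We then get a nonzero $1$-form on $X^\circ$ fixed by $\xi$. It extends to $X$, in contradiction with Lemma~(1.2). Theorem~2 follows.\qed
\msn
{\bf 2.6.~Proofs of Theorem~1 and Corollary~1.} If the Picard number is one, every nonzero effective divisor is ample, and so has positive degree on every curve. Thus Theorem~2 implies Theorem~1.

For Corollary~1, apply the same remark to $\Delta\sim(1-p)K_X$. If $\Delta\ne0$, then $X$ is Fano, and Theorem~1 applies. If $\Delta=0$, then $K_X$ is numerically trivial. An $F$-liftable smooth projective variety with this property has a finite \'etale Galois covering by an ordinary abelian variety, by \cite{MS} (see also \cite{AWZ1}).\qed

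\sect{3. Compatible divisors}
In this section we determine the compatible divisors on $\PP^n$ by restricting logarithmic forms to a general line.
\msn
{\bf 3.1.~Residues.} Let $D$ be a reduced divisor compatible with $\Ft$. For a local equation $\tilde s$ of $\widetilde D$, we have $\Ft^*\tilde s=(1+pv)\,\tilde s^p$ with $v\in\OO_X$. So (1.1.1) gives
$$\xi(\dd s/s)=\dd s/s+\dd v.\leqno(3.1.1)$$
Hence $\xi$ acts on the vector bundle $\E:=\Om(\log D)$ over $X\setminus{\rm Sing}\,D$, and $\Delta\ge(p-1)D$. Moreover ${\rm res}\,\xi(\om)=({\rm res}\,\om)^p$. So the residue of a fixed section of $\E$ along each irreducible component of $D$ is a constant in $\FF_p$.
\msn
{\bf 3.2.~Lemma.} {\it If $p=2$ and $n\ge2$, no irreducible reduced quadric in $\PP^n$ is compatible with a Frobenius lifting.}
\msn
{\it Proof.} In suitable coordinates the equation of the quadric is
$$Q=x_0x_1+\dots+x_{2m-2}x_{2m-1}+\epsilon\,x_{2m}^2\quad(m\ge1,\ \epsilon\in\{0,1\}),$$
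where $m\ge2$ or $\epsilon=1$. Let $Q_0$ be the same polynomial over $W_2(k)$. The only lifting of $\PP^n$ is $\PP^n_{W_2(k)}$, and $\Ft$ is given by $x_i\mapsto x_i^2+2g_i$ with $g_i$ quadratic forms. An equation of a compatible lifting has the form $\widetilde Q=Q_0+2R$, and satisfies $\Ft^*\widetilde Q=(1+2c)\widetilde Q^2$ with $c\in k$. Subtracting $Q_0(x_0^2,\dots,x_n^2)$ and dividing by $2$, we get
$$\textstyle\sum_i(\partial Q/\partial x_i)^2g_i+R^2=G+cQ^2,\leqno(3.2.1)$$
where $G$ is the sum of the products of two distinct monomials of $Q$. Now $G$ contains $x_0x_1x_2x_3$ if $m\ge2$, and $x_0x_1x_2^2$ if $m=1$. This monomial is not a square, and does not belong to $(x_0^2,\dots,x_{2m-1}^2)$. So (3.2.1) is impossible.\qed
\msn
{\bf 3.3.~Proof of Theorem~3.} We have $X\cong\PP^n$ by Theorem~1. Put $d:=\deg D$. The inequality $\Delta\ge(p-1)D$ gives $d\le n+1$. So we may assume $n\ge2$ and $d\ge2$. Choose a line $\ell$ meeting $U$ with the following properties.
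\ms
(a) It meets $D$ transversally at $d$ smooth points.

(b) Its inverse image in each connected component of $V_U$ is irreducible.

(c) If a rational $1$-form fixed by $\xi$ has a pole as a section of $\E$, then so does its restriction to $\ell$, as a section of $\E|_\ell$.
\ms
A general line has these properties. For (b) this is Bertini's irreducibility theorem \cite[6.10]{Jo}. For (c), note that there are at most $p^n$ fixed rational forms.

Consider the exact sequence
$$0\to\OO_\ell(-1)^{n-1}\to\E|_\ell\to\OO_\ell(d-2)\to0.$$
It shows that every line bundle summand of $\E|_\ell$ has degree at least $-1$. If the largest degree $a$ were positive, the map $F^*\E|_\ell\to\E|_\ell$ would vanish on a summand $\OO(pa)$. This is impossible, as $\ell$ meets $U$. Comparing degrees, we find
$$\E|_\ell\cong\OO_\ell^{\,d-1}\oplus\OO_\ell(-1)^{n+1-d}.\leqno(3.3.1)$$
Since $H^0(\Om|_\ell)=0$, taking residues identifies $H^0(\E|_\ell)$ with the hyperplane
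$$\{\,r_1+\dots+r_d=0\,\}\subset k^d.\leqno(3.3.2)$$

By (1.3), the space $H^0(\E|_\ell)$ is spanned by fixed sections. Each of them gives a section of $V_U$ over $\ell\cap U$. By (b), the component of $V_U$ containing it has degree one over $U$. So it is the restriction of a fixed rational form, and this form is a global section of $\E$ by (c). By (3.1), we conclude that $r_i=r_j$ holds on the whole hyperplane (3.3.2) whenever the $i$-th and $j$-th points of $\ell\cap D$ lie on the same component of $D$. For $i\ne j$ this forces $d=p=2$, which is the case excluded by Lemma~(3.2).

So $D$ is a union of hyperplanes $\{l_i=0\}$, $1\le i\le d$. The forms $\dd\log(l_i/l_1)$ with $i\ge2$ restrict to a basis of $H^0(\E|_\ell)$, as their residues show. By (3.3.1) they are linearly independent at every point of $\ell\setminus D$. A linear relation between the $l_i$ would contradict this. Hence the $l_i$ are part of a system of homogeneous coordinates.\qed

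\sect{4. Examples}
The two examples below illustrate the two cases in the proof of Proposition~(2.4).
\msn
{\bf 4.1.~Example.} Assume $p\ge3$. Let $X=\PP^1\times\PP^1$, with the lifting given on the first factor by $x\mapsto x^p-px$, and with any lifting on the second. Let $H$ parametrize the fibers of the first projection. Then $b=1$, and $\W$ is generically spanned by $\dd x$. We have $\xi(\dd x)=(x^{p-1}-1)\,\dd x$, so the nonzero fixed vectors of $\W$ are the branches of
$$(x^{p-1}-1)^{-1/(p-1)}\,\dd x.$$
They are ramified along the fibers over $\FF_p^*$, which are free curves. This is why $Y$ is defined in (2.2) by the {\it subspace} spanned by fixed vectors. The covering defined by an individual fixed vector need not be trivial.
\msn
{\bf 4.2.~Example.} Let $X$ be the blow-up of $\PP^n$ at a point ($n\ge2$), with any Frobenius lifting. The exceptional divisor $D$ is covered by lines with
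$$\ph^*\Om\cong\OO(1)\oplus\OO(-1)^{n-2}\oplus\OO(-2),$$
where the first summand is the conormal bundle of $D$. So $a=r=1$ in (2.1). By Proposition~1, the multiplicity of $D$ in $\Delta$ is $p-1$, and $V_U\to U$ is unramified along $D$, whichever lifting is chosen. The free curves of minimal degree are the fibers of $X\to\PP^{n-1}$. The divisor $Z$ constructed in (2.5) is the pull-back of a hypersurface of degree $(p-1)n$.

\end{document}
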